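\documentclass[12pt]{article}

\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\def\cC{{\mathcal{C}}}
\def\cH{{\mathcal{H}}}
\def\cK{{\mathcal{K}}}
\def\cM{{\mathcal{M}}}
\def\cP{{\mathcal{P}}}
\def\cR{{\mathcal{R}}}
\def\cT{{\mathcal{T}}}
\def\bbA{\mathbb{A}}
\def\bbC{\mathbb{C}}
\def\bbZ{\mathbb{Z}}
\def\Hom{\mathrm{Hom}}
\def\tr{\mathrm{tr}}
\newcommand{\vx}[1]{\langle #1\rangle}
\newcommand{\ul}[1]{\underline{#1}}

\title{The odd abelian groups which carry\\ Haagerup--Izumi fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the abelian groups $G$ of odd order whose Haagerup--Izumi fusions are realised by a fusion category, unitary or not. They are the groups generated by two elements. If the invertible objects have trivial associator, as in the endomorphism realisations of Izumi and Evans--Gannon, then $G$ must be cyclic. In particular no non-cyclic group of odd order has a Haagerup--Izumi subfactor. Existence follows from the recent constructions for cyclic groups, and our contribution is the obstruction. We find it by enlarging the category to one whose fusion algebra is a Yokonuma--Hecke algebra, and computing a trace on the resulting tube algebra in two ways.
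\end{abstract}

{\footnotesize
\tableofcontents
}

\section{Introduction}

The Haagerup subfactor \cite{Haag,AH} is the basic example of a quantum symmetry which was not found through groups or quantum groups. Izumi \cite{iz3} placed it in a family, with one potential member for each finite abelian group $G$ of odd order. The simple objects are $\alpha_g$ and $\alpha_g\rho$ for $g\in G$, and the fusions are
\begin{equation}\label{HI}
[\alpha_g][\alpha_h]=[\alpha_{g+h}]\,,\quad [\alpha_g][\rho]=[\alpha_g\rho]=[\rho][\alpha_{-g}]\,,\quad
[\rho]^2=[\alpha_0]+\sum{}_g\,[\alpha_g\rho]\,.
\end{equation}
We call a fusion category over $\bbC$ with these fusions a \textit{Haagerup--Izumi category} for $G$. Its invertible objects span a subcategory $\cC_0\cong\mathrm{Vec}_G^\Omega$, where $\Omega\in H^3(G,\bbC^\times)$. We say the category is \textit{untwisted} if $\Omega$ is trivial. A \textit{Haagerup--Izumi subfactor} is a unitary such category together with a Q-system on $1\oplus\rho$. The Haagerup subfactor has $G=\bbZ_3$.

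Izumi constructed the subfactors for $\bbZ_3$ and $\bbZ_5$ by Cuntz algebra endomorphisms, and Evans--Gannon \cite{EG2} found several more. In \cite{EG} they removed unitarity from the method, and reduced the construction of untwisted categories to a system of polynomial equations. This year Huang \cite{Hu} and Gannon--Schopieray--Yadav \cite{GSY} used the double sine function to construct untwisted categories for every \textit{cyclic} group of odd order. Radchenko--Wheeler \cite{RW} constructed the closely related near-group categories for all groups $\bbZ_a\times\bbZ_b$, from quantum dilogarithms attached to real quadratic fields.

This leaves the other half of the existence problem: which groups do not occur? The equations make sense for every $G$, and the constructions just mentioned say nothing about solutions which might arise in some other way. It was shown in \cite{EG2} that Izumi's Q-system equations have no solution for $\bbZ_3\times\bbZ_3$. Whether that group has any untwisted category was left open in section 6.3 of \cite{EG}. We know of no earlier obstruction which applies to all non-cyclic groups.

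The purpose of this paper is to settle the problem for every odd order. The double of $\cC_0$ turns out to be pointed, so its simple objects form an abelian group $\Gamma$ of order $|G|^2$. This is an extension of $G$ by its dual $\widehat G$, and equals $G\times\widehat G$ in the untwisted case. Our main result (Theorem 2) is that
\begin{center}
\textit{in any Haagerup--Izumi category of odd order, $\Gamma$ is generated by two elements.}
\end{center}
We assume neither unitarity nor a pivotal structure. Combining this with \cite{Hu,GSY}, we obtain in Theorem 3 a complete answer:
\begin{itemize}
\item the fusions \eqref{HI} are realised by a fusion category iff $G$ is generated by two elements;
\item they are realised by an untwisted one iff $G$ is cyclic;
\item a Haagerup--Izumi subfactor can exist only if $G$ is cyclic.
\end{itemize}
In particular, the equations of \cite{EG} have no solution for any non-cyclic $G$.

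Our approach is to regard \eqref{HI} as the rank one case of the relations of a Yokonuma--Hecke algebra \cite{Yo}. Such an algebra describes the double cosets of the unipotent subgroup in a finite reductive group. From a Haagerup--Izumi category we build a fusion category $\cH_n$ which plays this role for $GL_n$. The $p$-rank of $\Gamma$ is then detected in the double of $\cH_p$.

Several ideas are borrowed. We construct $\cH_n$ by a categorical version of the classical construction of Hecke algebras from commuting left and right operators (\cite{Bou}, Ch.~IV, \S2, Exercise 23). The one calculation this needs resembles the calculus of weaves in \cite{CGGS}. Our use of a Coxeter element was suggested by Steinberg's cross-section of the regular conjugacy classes \cite{St}. The intertwiner manipulations in section 3 follow \cite{iz3} and section 4 of \cite{EG}.

Section 2 previews the argument. Section 3 puts an arbitrary Haagerup--Izumi category into a normal form, and section 4 constructs $\cH_n$. Section 5 proves the obstruction, and section 6 deduces the classification. Throughout, $|G|$ is odd.

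\section{The Haagerup category}

Before turning to proofs, we describe what they give for the Haagerup category, where $G=\bbZ_3$ and $\Gamma=\bbZ_3^2$.

The category $\cH_3$ has 162 simple objects $xT_w$, with $x\in G^3$ and $w\in S_3$. It is graded by $G$, so a character $\psi$ of order 3 acts on its tube algebra. Take the corner of the tube algebra at $T_w$, for $w$ a 3-cycle, and keep the part with trivial `central character'. This is a semisimple algebra, and the fusions alone show that $\psi$ has trace 3 on it. On the other hand, every matrix summand contributes a non-negative amount to that trace. We can exhibit $|\Gamma|/3=3$ one-dimensional summands fixed by $\psi$, which are analogues of principal series representations of $GL_3$. They account for the trace exactly.

For an untwisted category with $G=\bbZ_3\times\bbZ_3$, the trace would still be 3, but there would be $81/3=27$ such summands. So no such category exists.

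\section{Haagerup--Izumi categories: deconstruction}

In a strict tensor category we use the notation of endomorphisms. Thus $X(y)$ means $\mathrm{id}_X\otimes y$, we write $y$ also for $y\otimes\mathrm{id}_X$, and the product of morphisms is composition. Then $rX(y)=X'(y)r$ for any $r\in\Hom(X,X')$.

Let $B$ be a finite abelian group with a symmetric bicharacter $\beta$, and let $\Lambda$ be a subgroup on which $\beta$ is trivial. Write $\cP(B,\beta,\Lambda)$ for the following strict fusion category. Its objects are direct sums of objects $\alpha_g$ ($g\in B$), with $\alpha_g\alpha_h=\alpha_{g+h}$. For $\lambda\in\Lambda$ the space $\Hom(\alpha_{g+\lambda},\alpha_g)$ is spanned by an isomorphism $u_\lambda$, where
$$u_\lambda u_{\lambda'}=u_{\lambda+\lambda'}\,,\qquad \alpha_g(u_\lambda)=\beta(g,\lambda)\,u_\lambda\,,$$
and the other spaces $\Hom(\alpha_h,\alpha_g)$ vanish. This is the de-equivariantisation by $\Lambda$ of the pointed category with braiding $\beta$. Its simple objects are parametrised by $B/\Lambda$, and $\beta(g,\cdot)$ is a half-braiding for $\alpha_g$. An automorphism of $B$ preserving $\beta$ and $\Lambda$ acts strictly on it.

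\medskip\noindent\textbf{Lemma 1.} Let $\cC$ be a Haagerup--Izumi category for $G$.

\smallskip\noindent\textbf{(a)} The double of $\cC_0$ is pointed. Let $\Gamma$ be its group of simple objects, and $\Lambda$ the kernel of the forgetful map $\Gamma\to G$. Then $\cC_0\cong\cP(\Gamma,\beta,\Lambda)$ for a nondegenerate symmetric bicharacter $\beta$, and $\lambda\mapsto\beta(\lambda,\cdot)$ is an isomorphism $\Lambda\to\widehat G$.

\smallskip\noindent\textbf{(b)} $\cC$ is equivalent to a strict category containing $\cP(\Gamma,\beta,\Lambda)$, whose objects are direct sums of the $\alpha_g\rho^m$ ($g\in\Gamma$, $m\ge0$), and in which $\rho\alpha_g=\alpha_{-g}\rho$ and $\rho(u_\lambda)=u_{-\lambda}$.

\medskip\noindent\textit{Proof.} Tensoring with $\rho$ on either side is an equivalence from $\cC_0$ to the subcategory spanned by the $\alpha_g\rho$. So there is a tensor autoequivalence $\theta$ of $\cC_0$, inducing $-1$ on $G$, with natural isomorphisms $\rho\otimes x\cong\theta(x)\otimes\rho$ compatible with tensor products. Applying these twice, and restricting to the unique invertible summand of $\rho^2$, gives $\theta^2\cong\mathrm{id}$.

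The antisymmetrisation of $\Omega$ is a tricharacter on $G$, and is the obstruction to lifting the elements of $G$ to the double. It is preserved by $\theta$ and inverted by $-1$, so it is trivial because $|G|$ is odd. The double therefore has $|G|^2$ invertible objects, and is pointed. A pointed braided category of odd order has trivial associator and a braiding given by a symmetric bicharacter. Finally, $\cC_0$ is the de-equivariantisation of its double by the Lagrangian subgroup $\Lambda$ \cite{DGNO}. This proves (a).

Let $\iota$ be the strict involution of $\cP(\Gamma,\beta,\Lambda)$ given by $-1$. Then $\theta$ differs from $\iota$ by an autoequivalence fixing all objects, that is by a class $\xi\in H^2(G,\bbC^\times)$. This group consists of the alternating bicharacters, so $-1$ acts trivially on it. Hence $\theta^2\cong\mathrm{id}$ gives $\xi^2=1$, and so $\xi=1$. Thus $\theta\cong\iota$, and $(g,m)\mapsto\alpha_g\rho^m$ is a tensor functor on the monoid $\Gamma\rtimes\bbZ_{\ge0}$. Take the elements of that monoid as objects, with the morphism spaces of $\cC$, and adjoin direct sums. This gives (b). \qquad\textit{QED}\medskip

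From now on $\cC$ has this form, and labels $g,h,k,\ldots$ lie in $\Gamma$. Choose $s\in\Hom(1,\rho^2)$ and $t_0\in\Hom(\rho,\rho^2)$, with left inverses $s'$ and $t_0'$. Since 2 is invertible on $\Gamma$, we can define $t_g\in\Hom(\alpha_g\rho,\rho^2)$ and its left inverse $t'_g$ by
\begin{equation}\label{equiv}
\alpha_h(t_g)=t_{g+2h}\,,\qquad \alpha_h(t'_g)=t'_{g+2h}\,.
\end{equation}
Then $ss'+\sum_g t_gt_g'=1$, the sum being over representatives of $\Gamma/\Lambda$. The scalar $a=s'\rho(s)$ is non-zero by rigidity. We have $\alpha_h(s)=\chi(h)s$ for a character $\chi$, and applying $\alpha_h$ to $a=s'\rho(s)$ gives $\chi^2=1$. Hence $\alpha_h(s)=s$ and $\alpha_h(s')=s'$.

There are scalars $b,c,\omega$, with $\omega\ne0$, such that
\begin{equation}\label{bcw}
t'_g\rho(s)=b\,t_g\,,\qquad s'\rho(t_g)=c\,t'_{-g}\,,\qquad \rho(t_g)s=\omega\,t_{-g}s\,.
\end{equation}
For $g=0$ this holds because the relevant spaces are one-dimensional, and \eqref{equiv} then gives all $g$. The space $\Hom(\alpha_k\rho,\rho^3)$ contains the vectors
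$$L^k_g=t_gt_{g+k}\,,\qquad R^k_g=\rho(t_g)t_{k-g}\,,$$
and for $k=0$ also $L_\infty=s$ and $R_\infty=\rho(s)$. Note that
\begin{equation}\label{shift}
\alpha_h(L^k_g)=L^k_{g+2h}\,,\quad \alpha_h(R^k_g)=R^k_{g-2h}\,,\quad \alpha_h(L_\infty)=L_\infty\,,\quad \alpha_h(R_\infty)=R_\infty\,.
\end{equation}
The change of basis from the $L$'s to the $R$'s is the unknown matrix in the equations of \cite{iz3,EG}. We need only one of its symmetries.

\medskip\noindent\textbf{Lemma 2.} We have $\omega^3=1$. The linear map $\Theta(f)=a^{-1}s'\rho(f)\rho(s)$, from $\Hom(\alpha_k\rho,\rho^3)$ to $\Hom(\alpha_{-k}\rho,\rho^3)$, satisfies
$$\Theta(L^k_g)=\omega R^{-k}_{g-k}\,,\quad \Theta(R^k_g)=\omega^{-1}L^{-k}_g\,,\quad \Theta(L_\infty)=R_\infty\,,\quad\Theta(R_\infty)=L_\infty\,.$$

\noindent\textit{Proof.} We use \eqref{bcw}, together with $s'\rho^2(y)=ys'$ and $t'_g\rho^2(y)=\rho(\alpha_{-g}(y))t'_g$. First,
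$$bc\,t_0=s'\rho(t_0s)=\omega^{-1}s'\rho^2(t_0)\rho(s)=\omega^{-1}a\,t_0\,,$$
so $a=\omega bc$, and in particular $b\ne0$. Next,
\begin{align*}
a\,\Theta(L^k_g)&=c\,t'_{-g}\,\rho(t_{g+k}s)=\omega^{-1}c\,t'_{-g}\,\rho^2(t_{-g-k})\rho(s)=\omega^{-1}bc\,\rho(t_{g-k})t_{-g}\,,\\
a\,\Theta(R^k_g)&=t_g\,s'\rho(t_{k-g})\rho(s)=bc\,t_gt_{g-k}\,.
\end{align*}
Thus $\Theta(L^k_g)=\omega^{-2}R^{-k}_{g-k}$ and $\Theta(R^k_g)=\omega^{-1}L^{-k}_g$. The formulas for $L_\infty$ and $R_\infty$ are immediate. So for $k=0$, $\Theta^2$ fixes $L_\infty$ and $R_\infty$, and multiplies each $L^0_g$ by $\omega^{-3}$. But $R_\infty=aL_\infty+b\sum_gL^0_g$ with $b\neq0$. Hence $\omega^3=1$. \qquad\textit{QED}

\section{Reconstruction in higher rank}

Fix $n\ge2$, and let $\sigma_i=(i,i+1)\in S_n$. We write $w<w'$ when $w'$ is longer than $w$. For $g$ in $\Gamma$ or $G$, let $g^{(i)}$ be the $n$-tuple with $g$ in place $i$, $-g$ in place $i+1$, and 0 elsewhere. This section proves the following.

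\medskip\noindent\textbf{Theorem 1.} Let $\cC$ be a Haagerup--Izumi category for $G$.

\smallskip\noindent\textbf{(a)} There is a fusion category $\cH_n$ whose simple objects are $xT_w$, for $x\in G^n$ and $w\in S_n$. Here $T_e=1$ and the $x$ multiply as in $G^n$. Writing $T_i=T_{\sigma_i}$, the fusions are determined by
\begin{equation}\label{YH}
T_wx=w(x)T_w\,,\qquad T_iT_w=T_{\sigma_iw}\ \text{ if }w<\sigma_iw\,,\qquad T_i^2=1+\sum_{g\in G}g^{(i)}T_i\,.
\end{equation}
In particular $\cH_n$ is graded by $G$, with $\deg(xT_w)=x_1+\cdots+x_n$.

\smallskip\noindent\textbf{(b)} There is a homomorphism $g\mapsto\ul g$ from $\Gamma$ to the invertible objects of the double of $\cH_n$. The object underlying $\ul g$ is the image of $(g,\ldots,g)$ in $G^n$, and the double braiding of $\ul g$ with $\ul h$ is $\beta(g,h)^n$. For $\lambda\in\Lambda$, $\ul\lambda$ is the unit object with half-braiding $X\mapsto\beta(\lambda,\deg X)$.

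\subsection{Commuting left and right actions}

Put $\beta_n(x,y)=\prod_i\beta(x_i,y_i)^{1/2}$, where we take the square roots of odd order. Let $\cT=\cP(\Gamma^n,\beta_n,\Lambda^n)$, and write its objects as $x$ rather than $\alpha_x$. The group $S_n$ acts strictly on $\cT$.

The group $\Gamma^n$ is the orthogonal direct sum of $\{g^{(i)}\}\cong(\Gamma,\beta)$ and the subgroup fixed by $\sigma_i$, and $\Lambda^n$ splits accordingly. Hence $\cT=\cC_0\boxtimes\cT_i$, where $\cT_i$ comes from the fixed subgroup, and $\sigma_i$ acts as $\iota\boxtimes\mathrm{id}$. Define
$$\cK_i=\cC\boxtimes\cT_i=\cT\oplus\cT\rho_i\,,\qquad\rho_i=\rho\boxtimes1\,.$$
Then $\rho_ix=\sigma_i(x)\rho_i$, for both objects and morphisms $x$ of $\cT$. In $\cK_i$, \eqref{equiv} becomes
\begin{equation}\label{torus}
x(s)=s\,,\qquad x(t_g)=t_{g+x_i-x_{i+1}}\qquad(x\in\Gamma^n)\,.
\end{equation}

Put $\eta=\omega^{-1}$. Let $\tau$ be the strict tensor automorphism of $\cC$ which fixes objects and multiplies $\Hom(\alpha_g\rho^m,\alpha_h\rho^{m'})$ by $\eta^{m'-m}$. Suppose $w\in S_n$ has $w(j)=i$ and $w(j+1)=i+1$. In a reduced wiring diagram for $w$, the strands $j$ and $j+1$ run parallel. Let $f$ be the number of strands which cross this pair, and define the tensor equivalence
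$$\kappa_{w,j}=\tau^f\boxtimes w:\ \cK_j\longrightarrow\cK_i\,.$$
It acts as $w$ on $\cT$, and sends $\rho_j$ to $\rho_i$. Crossing numbers add when lengths do, so
\begin{equation}\label{kappa}
\kappa_{vw,j}=\kappa_{v,i}\,\kappa_{w,j}\quad\text{if }\ell(vw)=\ell(v)+\ell(w)
\end{equation}
and the right side is defined.

Now let $\cM=\bigoplus_{w\in S_n}\cT T_w$. Here $\cT T_w$ is a copy of $\cT$, made into a $\cT$-bimodule category by $T_wx=w(x)T_w$. For $w<\sigma_iw$, identify $\cT T_w\oplus\cT T_{\sigma_iw}$ with $\cK_i$ by setting $\rho_iT_w=T_{\sigma_iw}$. This makes $\cM$ a left $\cK_i$-module category, free on those $T_w$. In the same way $\cM$ is a free right $\cK_j$-module category, with $T_w\rho_j=T_{w\sigma_j}$ for $w<w\sigma_j$. All these actions extend those of $\cT$.

We make $\cM$ a $\cK_i$-$\cK_j$-bimodule category, one double coset $\langle\sigma_i\rangle w\langle\sigma_j\rangle$ at a time. Let $w$ be its shortest element.
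\begin{itemize}
\item[(i)] If $\sigma_iw\ne w\sigma_j$, the four corresponding summands of $\cM$ form the free bimodule category $\cK_i\boxtimes_\cT\cT T_w\boxtimes_\cT\cK_j$.
\item[(ii)] If $\sigma_iw=w\sigma_j$, then $w(j)=i$ and $w(j+1)=i+1$. The two corresponding summands form $\cK_i$, on which $\cK_j$ acts from the right through $\kappa_{w,j}$.
\end{itemize}
In both cases the one-sided actions are those already defined. The isomorphism $(XM)Y\cong X(MY)$ is the tautological one when $X$ or $Y$ lies in $\cT$.

A word $i_1\cdots i_r$ will denote the object $\rho_{i_1}\cdots\rho_{i_r}T_e$ of $\cM$. Since the actions commute and $\rho_iT_e=T_e\rho_i$, we may insert $T_e$ anywhere in the word. So a morphism between words can be extended by further letters on either side. There are two kinds we need.

A \textit{vertex} is one of the morphisms $t_g$ or $s$ of $\cK_i$, whose target is a double letter $ii$. We denote these by $\vx g_i$ and $\vx\infty_i$, and give them weights $|g|=1$ and $|\infty|=2$. A \textit{braid move} is the identity map between the two reduced words $i\,j\,i$ and $j\,i\,j$, for $|i-j|=1$. A vertex acts by a natural transformation, so it commutes with any morphism applied to a disjoint part of the word. It is not automatic that two disjoint braid moves commute. We prove that next.

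\subsection{The hexagon calculation}

Write $1,2$ for two adjacent indices.

\medskip\noindent\textbf{Lemma 3.} The two composites of braid moves
$$121121\to212121\to212212\qquad\text{and}\qquad121121\to121212\to212212$$
are equal.

\medskip\noindent\textit{Proof.} We compute the first composite. The inverse of the second is the first with $1$ and $2$ interchanged, and all the rules we use are symmetric in $1$ and $2$.

We identify $212121$ with the four words one braid move away from it, namely $121121$, $221221$, $211211$ and $212212$. We also identify words of length at most 5 which are related by braid moves. This is unambiguous, since on those words the graph of braid moves has no cycles.

Objects of $\cT$ will always be moved to the left end of a word. If $V$ has source $xB$, with $x\in\Gamma^n$ and $B$ a word, and $V'$ has target $B$, we write $V*V'$ for $V\circ x(V')$. Below, $x$ and $y$ denote labels in $\Gamma\cup\{\infty\}$. By (ii), applied to $\sigma_1\sigma_2$ and $\sigma_2\sigma_1$,
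\begin{equation}\label{push}
12\vx x_1=\eta^{|x|}\,\vx x_2\,12\,,\qquad 21\vx x_2=\eta^{|x|}\,\vx x_1\,21\,.
\end{equation}
For $\{i,j\}=\{1,2\}$, let $E_i(x,y)=\vx x_i\,j\,\vx y_i$. This is the $*$-product of its left vertex and its right vertex, in that order. By \eqref{torus} and $\sigma_j(y^{(i)})=y^{(1)}+y^{(2)}$, it is also the $*$-product in the opposite order, provided the left label $x$ is replaced by $x-y$. (Here $\infty\pm y=\infty$ and $x-\infty=x$.)

Decomposing double letters gives the following maps into $121121$:
\begin{align*}
u(g;x,y)&=12\vx g_1 21*E_1(x,y)&&(g\in\Gamma)\,,\\
u(\infty;x)&=12\vx\infty_1 21*1\vx x_2 1&&(x\in\Gamma)\,,\\
u(\infty;\infty,y)&=12\vx\infty_1 21*1\vx\infty_2 1*\vx y_1\,.
\end{align*}
As the labels run over representatives modulo $\Lambda$, these express $121121$ as a direct sum of simple objects. Define maps $v$ into $212212$ by interchanging $1$ and $2$.

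We express both families through the map into $212121$ given by
$$J_x=221\vx x_2 1=\eta^{|x|}\,2\vx x_1 211\,.$$
For $x\in\Gamma$ its source is $(x^{(1)}+x^{(2)})\,222\,12$. If $\phi$ is a morphism of $\cK_2$ with target $\rho_2^3$, we write $J_x[\phi]=J_x*(\phi\,12)$. The source of $J_\infty$ is $2211$.

Let $Y$ be the vertex $\vx y_1$ on the last two letters. Two applications of \eqref{push} give
\begin{align*}
u(g;x,y)&=\eta^{1-|x|}\,\vx g_2 1221*21\vx x_2 1*Y\\
&=\eta^{1-|x|}\,E_2(g,x)1*Y=\eta^{1-|x|}\,J_x*\vx{g-x}_2*Y\,,
\end{align*}
where $\vx{g-x}_2$ is on the first two letters. If $x\in\Gamma$, then $Y=12\vx y_1=\eta^{|y|}\vx y_2 12$.

Similarly, let $X$ be the vertex $\vx{x-y}_2$ on the first two letters. Then
\begin{align*}
v(h;x,y)&=\eta^{|y|-1}\,2112\vx h_1*2\vx y_1 21*X\\
&=\eta^{|y|-1}\,2E_1(y+h,h)*X=\eta^{-1}J_{y+h}*\vx h_1*X\,,
\end{align*}
where $\vx h_1$ is on the last two letters. If $y\in\Gamma$, that vertex is $212\vx h_1=\eta\,2\vx h_2 12$.

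The maps with first label $\infty$ are handled by the same steps. Altogether, using $\eta^3=1$, we obtain
\begin{align}
u(g;x,y)&=\eta^{|y|}J_x\big[\vx{g-x}2*\vx y\big]\,,& u(\infty;x)&=\eta^2J_x[L_\infty]&&(x\in\Gamma)\,,\label{uform}\\
v(h;x,y)&=J_{y+h}\big[2\vx h*\vx{x-y}\big]\,,& v(\infty;y)&=\eta^2J_y[R_\infty]&&(y\in\Gamma)\,.\label{vform}
\end{align}
Each of the remaining maps $u(g;\infty,y)$, $u(\infty;\infty,y)$, $v(h;x,\infty)$ and $v(\infty;\infty,x)$ equals $\eta^{-1}J_\infty*\vx{\cdot}_2\vx{\cdot}_1$ for suitable labels.

Now compare the $u$'s and $v$'s with a given source $zT_w$, where $z\in\Gamma^n$. Suppose first that $w\ne\sigma_1\sigma_2\sigma_1$. Then the labels are determined by $z$, so there is one $u$ and one $v$. We claim they are equal. For $w=e,\sigma_1,\sigma_2,\sigma_2\sigma_1$, both have the form $\eta^{-1}J_\infty*\vx\cdot_2\vx\cdot_1$, in which the labels are again determined by $z$. For $w=\sigma_1\sigma_2$ they are
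$$u(g;x,\infty)=\eta^2J_x[t_{g-x}s]\,,\qquad v(h;\infty,y)=J_{y+h}[\rho(t_h)s]\,,$$
with $x=y+h$ and $g-x=-h$. These agree by \eqref{bcw}, since $\eta^2=\omega$. So the first composite sends $u$ to $v$. By symmetry the second does too.

Finally take $w=\sigma_1\sigma_2\sigma_1$ and $z=l^{(1)}+m^{(2)}$. We choose $l=m$ whenever they agree modulo $\Lambda$, and put $k=m-l$. The maps with this source are
$$u_g=u(g;l,m-g)\,,\qquad v_h=v(h;m,l-h)\,,$$
together with $u_\infty=u(\infty;l)$ and $v_\infty=v(\infty;l)$ when $k=0$. By \eqref{uform} and \eqref{vform}, under the first composite
\begin{equation}\label{first}
(u_g,\ v_h,\ u_\infty,\ v_\infty)\quad\text{correspond to}\quad(\eta L^k_{g-l},\ R^k_h,\ \eta^2L_\infty,\ \eta^2R_\infty)
\end{equation}
through the injective map $J_l[\,\cdot\,]$. Interchanging $1$ and $2$, under the second composite
\begin{equation}\label{second}
(u_g,\ v_h,\ u_\infty,\ v_\infty)\quad\text{correspond to}\quad(R^{-k}_g,\ \eta L^{-k}_{h-m},\ \eta^2R_\infty,\ \eta^2L_\infty)\,.
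\end{equation}
By Lemma 2 and \eqref{shift}, the linear map $f\mapsto\alpha_{-m/2}(\Theta(f))$ carries the vectors in \eqref{first} to those in \eqref{second}. So both composites give the same expression for each $u$ in terms of the $v$'s. \qquad\textit{QED}

\subsection{Proof of Theorem 1}

Let $\cR$ be the tensor category of linear functors $\Phi:\cM\to\cM$ equipped, for every $j$, with the structure of a right $\cK_j$-module functor, these structures agreeing on $\cT$. The left actions give tensor functors $\cK_i\to\cR$ which agree on $\cT$.

Since $\cM$ is free over each $\cK_j$, a morphism $\Phi\to\Phi'$ in $\cR$ is the same as a family of maps $\phi_w:\Phi(T_w)\to\Phi'(T_w)$ satisfying
\begin{equation}\label{natural}
\phi_{w\sigma_j}=\phi_w\,\rho_j\qquad\text{whenever }w<w\sigma_j\,.
\end{equation}
Here $\phi_w\rho_j$ is the result of acting on $\phi_w$ from the right by $\rho_j$. In particular a morphism is determined by $\phi_e$, and is invertible if $\phi_e$ is.

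We claim that the $\rho_i$ satisfy the braid relations in $\cR$, up to isomorphism. Let $I$ be a pair of distinct indices, $W_I$ the subgroup they generate, and $\cM_I=\bigoplus_{v\in W_I}\cT T_v$. Let $\Phi,\Phi'$ be the two sides of the braid relation for $I$. Both send $T_e$ to $T_{w_I}$, where $w_I$ is the longest element of $W_I$. Take $\phi_e$ to be the identity.

We first extend $\phi$ to $W_I$, so that \eqref{natural} holds for $j\in I$. If the two indices are not adjacent, then $\cM_I$ is the regular bimodule category of a product $\cC\boxtimes\cC\boxtimes\cT'$. The two $\rho$'s commute in that product, which gives the extension. If they are adjacent, \eqref{natural} defines $\phi_v$ from a reduced word for $v$. Only $w_I$ has two reduced words, and Lemma 3 says that they give the same map.

Any $w\in S_n$ is uniquely $vu$, with $v\in W_I$ and $u$ the shortest element of $W_Iw$. The rule $T_v\mapsto T_{vu}$ identifies $\cM_I$ with a summand $\cM_Iu$ of $\cM$, as a left $\cK_i$-module category for both $i\in I$. Use it to transport $\phi_v$ to $\phi_{vu}$. To check \eqref{natural}, we use Deodhar's lemma (\cite{GP}, Lemma 2.1.2), which leaves two cases.
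\begin{itemize}
\item $u\sigma_j$ is shortest in its own coset $W_Iu\sigma_j$. Then $u<u\sigma_j$, and all the double cosets involved are of type (i). So right multiplication by $\rho_j$ is the tautological identification of the left module categories $\cM_Iu$ and $\cM_Iu\sigma_j$, and \eqref{natural} holds by definition.
\item $u\sigma_j=\sigma_ku$ for some $k\in I$. By \eqref{kappa}, the $\cK_i$-$\cK_j$-bimodule category $\cM_Iu$ is then the $\cK_i$-$\cK_k$-bimodule category $\cM_I$, with $\cK_j$ acting through $\kappa_{u,j}$. So \eqref{natural} follows from the same condition in $\cM_I$.
\end{itemize}
This proves the claim.

By Matsumoto's theorem (\cite{GP}, Theorem 1.2.2), the product of the $\rho_i$ along a reduced word for $w$ depends only on $w$, up to isomorphism in $\cR$. Call it $T_w$. The relations \eqref{YH} now hold in $\cR$, so the full subcategory $\cH_n$ of direct sums of the $xT_w$ is closed under tensor products. The functor $\Phi\mapsto\Phi(T_e)$ is faithful, and sends the $xT_w$ ($x\in G^n$) to distinct simple objects of $\cM$. Hence $\cH_n$ is semisimple, with these as its simple objects. It is rigid, because they are products of objects from the rigid categories $\cK_i$. This proves (a).

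For $g\in\Gamma$, the object $(g,\ldots,g)$ lies in every $\cT_j$. So it has a half-braiding in every $\cK_j$, given by $\beta_n$ on $\cT$ and the identity on $\rho_j$. Right multiplication by it is therefore an object $\ul g$ of $\cR$. Every $\Phi\in\cR$ commutes with $\ul g$ through its module structure, naturally and compatibly with tensor products. Taking every $\phi_w$ to be the identity in \eqref{natural} shows that $\ul g$ is isomorphic to left multiplication by $(g,\ldots,g)$. Thus $\ul g$ lies in the double of $\cH_n$, and its half-braiding restricts to the given one on each $\cK_j$. The formulas in (b) follow from the definition of $\beta_n$. \qquad\textit{QED to Theorem 1}

\section{The tube algebra and the obstruction}

\noindent\textbf{Theorem 2.} Let $\cC$ be any Haagerup--Izumi category for an abelian group $G$ of odd order. Then the group $\Gamma$ of simple objects of the double of $\cC_0$ is generated by two elements.

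\medskip
Fix a prime $p$ dividing $|G|$, and put $\Gamma[p]=\{g\in\Gamma\,|\,pg=0\}$. We must show that $|\Gamma[p]|\le p^2$. We work in the category $\cH=\cH_p$ of Theorem 1. Let $R$ be its complexified fusion algebra.

\subsection{A trace}

The tube algebra of $\cH$ is
$$\bbA=\bigoplus_{Y,Y',X}\Hom(XY',YX)\,,$$
summed over simple objects \cite{iz1,Mu}. The product of an $X$-component and an $X'$-component lies in the components of the summands of their tensor product. No pivotal structure is needed here: $\bbA$ is the endomorphism algebra of the sum of the objects of the double induced from the simple $Y$ \cite{BV}. The double is a fusion category \cite{ENO}, so $\bbA$ is semisimple. Its simple modules $V_Z$ correspond to the simple objects $Z$ of the double. If $1_Y$ is the idempotent belonging to $Y$, then $\dim1_YV_Z$ is the multiplicity of $Y$ in $Z$. The corner $1_1\bbA1_1$ is $R$.

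Choose $\lambda\in\Lambda$ of order $p$, and let $\psi=\beta(\lambda,\cdot)\in\widehat G$. Multiplying each $X$-component by $\psi(\deg X)$ defines an automorphism $\Psi$ of $\bbA$, of order $p$. By Theorem 1(b), it permutes the simple modules as tensoring with $\ul\lambda^{\pm1}$ does. (Such signs depend on conventions, and will not matter.)

The half-braiding of $\ul g$ defines a central element $c_g\in\bbA$, lying in the components with $X=\ul g$. It acts on $V_Z$ by the double braiding of $\ul g^{\pm1}$ with $Z$. Hence $e=|\Gamma|^{-1}\sum_{g\in\Gamma}c_g$ is a central idempotent. It is fixed by $\Psi$, because $\psi(\deg\ul g)=\psi(g)^p=1$.

Let $\gamma=\sigma_1\sigma_2\cdots\sigma_{p-1}$, which is a $p$-cycle. From now on put
$$Y=T_\gamma\,,\qquad\bbA_Y=1_Y\bbA1_Y=\bigoplus{}_X\,\Hom(XY,YX)\,.$$

We will use the primitive idempotents $f_\xi$ of $\bbC[G^p]\subset R$, indexed by $\xi\in\widehat G^p$. The elements $f_\xi T_w$ form a basis of $R$. We have $T_wf_\xi=f_{w\xi}T_w$ and $\Psi(f_\xi)=f_{\xi\psi^{-1}}$, where $\xi\psi^{-1}$ means that every coordinate is multiplied by $\psi^{-1}$. Call $\xi$ \textit{regular} if its coordinates are distinct. In that case $f_\xi\sum_gg^{(i)}=0$ for all $i$, and the same holds for each permutation of $\xi$. So \eqref{YH} gives
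\begin{equation}\label{regular}
f_\xi\,T_wT_{w'}=f_\xi\,T_{ww'}\qquad\text{for regular $\xi$ and all }w,w'\,.
\end{equation}

\medskip\noindent\textbf{Proposition 1.} The trace of $\Psi$ on $e\bbA_Y$ is $p$.

\medskip\noindent\textit{Proof.} The dimension of $\Hom(XY,YX)$ is the multiplicity of $X$ in $T_{\gamma^{-1}}XT_\gamma$. So the trace of $\Psi$ on $\bbA_Y$ is the trace of the operator
$$r\mapsto T_{\gamma^{-1}}\Psi(r)\,T_\gamma$$
on $R$. This operator sends $f_\xi R$ into $f_{\xi'}R$, where $\xi'=\gamma^{-1}(\xi\psi^{-1})$. We have $\xi'=\xi$ exactly when the coordinates of $\xi$ form a geometric progression with ratio $\psi$. There are $|G|$ such $\xi$, and all are regular because $\psi$ has order $p$. For these, \eqref{regular} shows that the operator sends $f_\xi T_w$ to $f_\xi T_{\gamma^{-1}w\gamma}$. The centraliser of $\gamma$ in $S_p$ has order $p$. Hence $\tr(\Psi|\bbA_Y)=p|G|$.

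If $g\in\Lambda$, then $c_g$ acts on $\bbA_Y$ by $\beta(g,\deg Y)^{\pm1}=1$. If $g\notin\Lambda$, then $c_g$ sends each $X$-component to the $\ul gX$-component, which is a different one, so $c_g\Psi$ has trace 0. Therefore $\tr(\Psi|e\bbA_Y)=p|G|\cdot|\Lambda|/|\Gamma|=p$. \qquad\textit{QED}

\subsection{The principal series}

\noindent\textbf{Proposition 2.} The algebra $e\bbA_Y$ has at least $|\Gamma[p]|/p$ one-dimensional simple summands fixed by $\Psi$.

\medskip\noindent\textit{Proof.} Take $\xi=(1,\psi,\ldots,\psi^{p-1})$. Since $\xi$ is regular, $f_\xi Rf_\xi=\bbC f_\xi$. Thus $f_\xi$ is a minimal idempotent of $\bbA$, and $\bbA f_\xi=V_{Z}$ for a simple object $Z$ of the double. We show that the objects $\ul gZ$, for $g\in\Gamma[p]$, give the required summands.

\smallskip\noindent\textit{The stabiliser of $Z$ in $\Gamma$ is $\langle\lambda\rangle$.} The object $Z$ contains 1. It is a summand of the object induced from 1, whose underlying object is $\bigoplus_XX^\vee X$. That sum contains no invertible object other than 1, since $G^p$ acts freely on the simple objects of $\cH$. So $\ul gZ\cong Z$ forces $g\in\Lambda$. For $g\in\Lambda$, the object $\ul gZ$ corresponds to the idempotent $f_{\xi\chi}$, where $\chi=\beta(g,\cdot)^{\pm1}$. This is equivalent to $f_\xi$ exactly when $f_\xi Rf_{\xi\chi}\ne0$, that is when $\xi\chi$ is a permutation of $\xi$. That happens iff $\chi\in\langle\psi\rangle$.

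Hence there are $|\Gamma[p]|/p$ distinct objects $\ul gZ$ with $g\in\Gamma[p]$, and each is fixed by $\ul\lambda$.

\smallskip\noindent\textit{The idempotent $e$ acts as $1$ on each of them.} The element $c_h1_1$ is $(h,\ldots,h)\in R$. So $c_h$ acts on $V_Z$ by $\psi(h)^{p(p-1)/2}$, which is 1 because $p$ is odd. Tensoring with $\ul g$ multiplies this by $\beta(h,g)^{\pm p}=1$.

\smallskip\noindent\textit{Each of them contains $Y$ exactly once.} The multiplicity of $Y$ in $\ul gZ$ is $\dim1_{Y'}\bbA f_\xi$, where $Y'=\ul g^{-1}Y$. Now $1_{Y'}\bbA1_1=\bigoplus_X\Hom(X,Y'X)$, and $G^p\subset R$ permutes these summands freely, by $X\mapsto Xx$. So every character of $G^p$ occurs in it equally often, and
$$\dim1_{Y'}\bbA f_\xi=\sum_{w\in S_p}\dim\Hom(\ul g\,T_w,\ T_1T_2\cdots T_{p-1}T_w)\,.$$
By \eqref{YH}, $T_iT_w$ is $T_{\sigma_iw}$ if $w<\sigma_iw$, and is $T_{\sigma_iw}+\sum_hh^{(i)}T_w$ otherwise. No non-empty subword of $\sigma_1\cdots\sigma_{p-1}$ is trivial in $S_p$. To return to $w$ we must therefore take one of the terms $h^{(i)}T_w$ at every step. This requires $\sigma_iw<w$ for all $i$, so $w$ is the longest element of $S_p$. The $|G|^{p-1}$ terms obtained in this way are the $xT_w$ with $\deg x=0$, each occurring once, since the $i$th step changes only coordinates $i$ and $i+1$. As $\deg\ul g=pg=0$, the sum equals 1. \qquad\textit{QED}

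\medskip\noindent\textit{Proof of Theorem 2.} The algebra $e\bbA_Y$ is a direct sum of matrix algebras, which $\Psi$ permutes. Those which are moved contribute 0 to the trace. On a fixed one, $\Psi$ is conjugation by a matrix $U$, which we can scale to have finite order. Its contribution is $\tr(U)\tr(U^{-1})=|\tr\,U|^2\ge0$, and equals 1 if the summand is one-dimensional. Propositions 1 and 2 now give
$$|\Gamma[p]|/p\le p\,.$$
This holds for every prime dividing $|\Gamma|=|G|^2$, so $\Gamma$ is generated by two elements. \qquad\textit{QED}

\section{The classification}

We use one result from \cite{Hu,GSY}: every cyclic group of odd order has an untwisted Haagerup--Izumi category. It enters only in the existence statements.

\medskip\noindent\textbf{Theorem 3.} Let $G$ be a finite abelian group of odd order.

\smallskip\noindent\textbf{(a)} There is a Haagerup--Izumi category for $G$ iff $G$ is generated by two elements.

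\smallskip\noindent\textbf{(b)} There is an untwisted one iff $G$ is cyclic.

\smallskip\noindent\textbf{(c)} If $1\oplus\rho$ has the structure of a separable algebra in some Haagerup--Izumi category for $G$, then $G$ is cyclic. In particular this holds if there is a Haagerup--Izumi subfactor for $G$.

\medskip\noindent\textit{Proof.} The group $G$ is a quotient of $\Gamma$, and $\Gamma\cong G\times\widehat G$ in the untwisted case. So Theorem 2 gives necessity in (a) and (b). Sufficiency in (b) is the result just quoted.

For sufficiency in (a), let $G=\bbZ_l\times\bbZ_m$. We use Morita duality with respect to a subgroup, as in \cite{GrSn} for $\bbZ_3$; see also \cite{GSY}. Take an untwisted category for $\bbZ_{lm}$. As in section 3, we can arrange $\alpha_g\alpha_h=\alpha_{g+h}$, $\rho\alpha_g=\alpha_{-g}\rho$ and $\alpha_g(s)=s$, now for $g,h\in\bbZ_{lm}$. Let $H$ be the subgroup of order $l$, and consider the fusion category of bimodules over the group algebra $A=\bigoplus_{h\in H}\alpha_h$.

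Let $A_{g,\chi}$ be $\alpha_gA$, with its right action twisted by $\chi\in\widehat H$. These bimodules are invertible, and form the group $(\bbZ_{lm}/H)\times\widehat H\cong G$. The bimodule $\rho'=A\rho=\rho A$ is simple, and $\rho'\otimes_AA_{g,\chi}\cong A_{-g,\bar\chi}\otimes_A\rho'$. The free bimodule on $\alpha_g\rho$ is $\bigoplus_\chi A_{g,\chi}\otimes_A\rho'$. Its endomorphism algebra has dimension $|H|$, so these simple summands are distinct. Every simple bimodule lies in a free one, so we have found them all. Finally, $\rho'\otimes_A\rho'=A\rho^2$. Conjugation by $\alpha_h$ fixes $s$, and carries the summand $\alpha_g\rho$ of $\rho^2$ to $\alpha_{g+2h}\rho$. So $A\rho^2$ is $A$ together with one free bimodule for each coset of $H$. These are the fusions \eqref{HI} for $G$.

For (c) it suffices to show that the category is untwisted; we recall the standard argument (compare \cite{iz4}). Let $M$ be the algebra $1\oplus\rho$, regarded as a right module over itself. The module category is semisimple, and $\Hom(XM,X'M)=\Hom(X,X'\oplus X'\rho)$. So $M$ is simple, and
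$$\dim\Hom(\alpha_gM,\rho M)=\delta_{g,0}\,,\qquad\dim\Hom(\alpha_g\rho M,\rho M)=1+\delta_{g,0}\,.$$
Hence $\rho M=M\oplus N$, where $N$ is simple and is not any $\alpha_gM$. For $g\ne0$ the common summand of $\alpha_g\rho M$ and $\rho M$ must then be $\alpha_gN\cong N$. Thus $N$ spans a module category of rank one over $\cC_0$, which forces $\Omega$ to be trivial. \qquad\textit{QED}\medskip

By Theorem 2(a) of \cite{EG}, any solution of the polynomial equations in Theorem 1 of that paper gives an untwisted category $\cC(G;\pm,\omega,A)$. So those equations have no solution for non-cyclic $G$, for either sign and any $\omega$. In particular there is no category $\cC(\bbZ_3\times\bbZ_3;\pm,\omega,A)$, and the only groups $G$ which arise in Conjecture 1 of \cite{EG} are the cyclic ones. The group $\bbZ_3\times\bbZ_3$ does have a twisted category, while $\bbZ_3\times\bbZ_3\times\bbZ_3$ has none at all.

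We have used odd order throughout, and characteristic zero in the positivity argument. The same bound should be expected for near-group categories of type $G+|G|$ \cite{EG4}, where it would be the converse of the existence theorem of \cite{RW}. We have not proved it there.

\begin{thebibliography}{99}
\begin{scriptsize}
\addcontentsline{toc}{section}{References}
\setlength{\parskip}{-1ex}

\bibitem{AH} Asaeda, M., Haagerup, U.: {\sl Exotic subfactors of finite depth with Jones indices $(5+\sqrt{13})/2$ and $(5+\sqrt{17})/2$.} Commun. Math. Phys. \textbf{202}, 1--63 (1999).

\bibitem{Bou} Bourbaki, N.: {\sl Groupes et alg\`ebres de Lie, Chapitres IV--VI.} Hermann, Paris, 1968.

\bibitem{BV} Brugui\`eres, A., Virelizier, A.: {\sl Quantum double of Hopf monads and categorical centers.} Trans. Amer. Math. Soc. \textbf{364}, 1225--1279 (2012).

\bibitem{CGGS} Casals, R., Gorsky, E., Gorsky, M., Simental, J.: {\sl Algebraic weaves and braid varieties.} arXiv:2012.06931.

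\bibitem{DGNO} Drinfeld, V., Gelaki, S., Nikshych, D., Ostrik, V.: {\sl On braided fusion categories I.} Selecta Math. \textbf{16}, 1--119 (2010).

\bibitem{ENO} Etingof, P., Nikshych, D., Ostrik, V.: {\sl On fusion categories.} Ann. Math. \textbf{162}, 581--642 (2005).

\bibitem{EG2} Evans, D. E., Gannon, T.: {\sl The exoticness and realisability of twisted Haagerup--Izumi modular data.} Commun. Math. Phys. \textbf{307}, 463--512 (2011).

\bibitem{EG4} Evans, D. E., Gannon, T.: {\sl Near-group fusion categories and their doubles.} Adv. Math. \textbf{255}, 586--640 (2014).

\bibitem{EG} Evans, D. E., Gannon, T.: {\sl Non-unitary fusion categories and their doubles via endomorphisms.} Adv. Math. \textbf{310}, 1--43 (2017).

\bibitem{GSY} Gannon, T., Schopieray, A., Yadav, H.: {\sl On Haagerup--Izumi fusion categories.} arXiv:2609.25185.

\bibitem{GP} Geck, M., Pfeiffer, G.: {\sl Characters of Finite Coxeter Groups and Iwahori--Hecke Algebras.} Oxford University Press, 2000.

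\bibitem{GrSn} Grossman, P., Snyder, N.: {\sl Quantum subgroups of the Haagerup fusion categories.} Commun. Math. Phys. \textbf{311}, 617--643 (2012).

\bibitem{Haag} Haagerup, U.: {\sl Principal graphs of subfactors in the index range $4<[M:N]<3+\sqrt2$.} In: Subfactors. World Scientific, 1994, pp. 1--38.

\bibitem{Hu} Huang, T.-C.: {\sl Cyclic Haagerup--Izumi fusion categories at every odd order.} arXiv:2609.15986.

\bibitem{iz1} Izumi, M.: {\sl The structure of sectors associated with Longo--Rehren inclusions, I. General theory.} Commun. Math. Phys. \textbf{213}, 127--179 (2000).

\bibitem{iz3} Izumi, M.: {\sl The structure of sectors associated with Longo--Rehren inclusions, II. Examples.} Rev. Math. Phys. \textbf{13}, 603--674 (2001).

\bibitem{iz4} Izumi, M.: {\sl The classification of $3^n$ subfactors and related fusion categories.} Quantum Topol. \textbf{9}, 473--562 (2018).

\bibitem{Mu} M\"uger, M.: {\sl From subfactors to categories and topology II. The quantum double of tensor categories and subfactors.} J. Pure Appl. Algebra \textbf{180}, 159--219 (2003).

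\bibitem{RW} Radchenko, D., Wheeler, C.: {\sl Real quadratic fields and finite quantum dilogarithms I.} arXiv:2609.21892.

\bibitem{St} Steinberg, R.: {\sl Regular elements of semisimple algebraic groups.} Publ. Math. IH\'ES \textbf{25}, 49--80 (1965).

\bibitem{Yo} Yokonuma, T.: {\sl Sur la structure des anneaux de Hecke d'un groupe de Chevalley fini.} C. R. Acad. Sci. Paris \textbf{264}, 344--347 (1967).

\end{scriptsize}
\end{thebibliography}

\end{document}
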